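\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Proof}{\noindent{\em Proof: }}
\newcommand{\T}{\mathcal T}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Equidistribution on moduli spaces of flat connections and a Sato--Tate law for simple closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the mapping class group orbit of a flat $SU(2)$ or $SO(3)$ connection on a closed surface of genus $g\ge3$ is equidistributed for the symplectic volume whenever the holonomy group is dense. The theorem holds for every such connection, with no averaging over the length parameter and no exceptional lengths. It follows that the holonomies along simple closed geodesics obey a Sato--Tate law, whose density is given by Witten's volume formula and is not that of Haar measure.

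The main step is a differential inequality for a Gaussian energy of measures on the tangent space to the moduli space, regarded as a function of the complex structure on the surface.
\end{abstract}

\section{Introduction}

Let $K=SU(2)$, let $\beta=\pm1\in K$, and let $\Sigma$ be a closed oriented surface of genus $g\ge3$. Put
\[
Y_\beta=\Bigl\{(h_1,\dots,h_{2g})\in K^{2g}:\ \prod_j[h_{2j-1},h_{2j}]=\beta\Bigr\},\qquad M=Y_\beta/K .
\]
For $\beta=1$ this is the moduli space of flat $K$ connections on $\Sigma$. Every flat $SO(3)$ connection comes from a point of $M$ for one of the two values of $\beta$.

Jeffrey [J], extending work of Goldman [G1] and Weinstein [W], wrote down differential forms for the generators of the cohomology of such spaces using only the fundamental group of $\Sigma$. The generator of degree two is the symplectic form. It is preserved by the mapping class group $\Mod$, and its top power defines an invariant probability measure $m$. Integrals over $M$ are the subject of Witten's formulas [Wi,JW,JK]. The present paper shows that $m$ can be recovered from the orbit of a single flat connection, provided only that its holonomy group is dense (Theorems \ref{t8} and \ref{t9}). This condition is necessary, since the remaining connections form a closed invariant set of measure zero.

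Here is a special case. Give $\Sigma$ a hyperbolic metric and let $\rho:\pi_1(\Sigma)\to K$ have dense image. For a closed geodesic $\mathsf c$, write $\tr\rho(\mathsf c)=2\cos\theta$ with $0\le\theta\le\pi$. Over all closed geodesics, ordered by length, $\theta$ has the Sato--Tate distribution $\frac2\pi\sin^2\theta\,d\theta$ (see [PP]). We prove that over the nonseparating {\em simple} closed geodesics its distribution is
\begin{equation}\label{1.1}
\frac{2}{\pi\,\zeta(2g-2)}\sum_{k\ge1}\frac{\sin^2k\theta}{k^{2g-2}}\;d\theta .
\end{equation}

We build on three theorems. Goldman [G2] proved that $m$ is ergodic, Previte and Xia [PX] proved that a connection with dense holonomy has a dense orbit, and Mirzakhani [Mi] counted simple closed geodesics. We work with the lift of the Teichm\"uller flow to the flat bundle with fibre $M$, which Forni and Goldman [FG] showed to be mixing. Mixing gives no information about an individual point of $M$.

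For independent random products there are results on individual orbits. These concern tori [BFLM], homogeneous spaces [BH], and diffeomorphisms satisfying hypotheses on their derivatives [BEFR,BZ]. Stationary measures on two-dimensional character varieties were classified in [CDM]. We take from [BFLM,BH] the plan of proving in turn that the distribution of the orbit has positive dimension, has full dimension, and converges.

In those papers the second step rests on discretized projection theorems. Here it comes from a direct calculation. To a measure on a tangent space of $M$ we attach an energy, formed from the $L^{1+\epsilon}$ norms of its Gaussian smoothings. The energy depends on the Hodge metric, and so is a function on Teichm\"uller space. Its Laplacian is, to first order in $\epsilon$, minus the square of a commutator. When these commutators vanish, the term of second order is again negative (Proposition \ref{p6.1}). Hence the energy decays along Teichm\"uller geodesics, and the dimension must grow. The use of subharmonicity follows Forni [F], and the Gaussian calculation is in the spirit of [BCCT]. We obtain no rate of convergence, and we do not treat genus two or groups of higher rank.

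Sections 2 and 3 collect what we need about the mapping class group and the Teichm\"uller flow, and Section 4 treats the Hodge metric. Section 5 proves that the dimension is positive. Section 6 contains the Gaussian calculation, which is used in Section 7 to prove that the dimension is full. The main theorems are stated and proved in Sections 8 and 9.

\section{The action of the mapping class group}

Put $n=6g-6$. The irreducible locus $M^\circ\subset M$ is a symplectic manifold of dimension $n$. Its complement $M^{ab}$ consists of the abelian representations, and is empty if $\beta=-1$. The group of signs $\{\pm1\}^{2g}$ acts on $M$.

Let $Z\subset M$ be the set of points whose holonomy group is not dense. By the classification of closed subgroups of $SO(3)$, it is the union of $M^{ab}$, the fixed sets of the nontrivial signs, and the finite set of points with polyhedral holonomy. Thus $Z$ is closed and $m(Z)=0$.

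Automorphisms of the free group which fix the product of commutators act on $M$, and those inducing the trivial mapping class act by signs. So $\Mod$ acts on the space $X$ defined by $X=M$ for $\beta=1$ and $X=M/\{\pm1\}^{2g}$ for $\beta=-1$, and a finite extension of $\Mod$ acts on $M$. This extension is residually finite, since finitely generated groups of automorphisms of a variety are [BL]. We may therefore fix a torsion free subgroup $\Gamma\subset\Mod$ of finite index which acts on $M$ and commutes with the signs.

\begin{theorem}\label{t2}
{\rm (a) [G2]} The action on $(M,m)$ is weakly mixing. In particular $\Gamma$ is ergodic.

{\rm (b) ([PX], Theorem 1.4)} Under the full group, every point of $M-Z$ has a dense orbit.
\end{theorem}

Let $(\T,d_T)$ be Teichm\"uller space, fix $o\in\T$, and put $|\gamma|=1+d_T(o,\gamma o)$. Let $d$ be the metric on $M$ induced by a bi-invariant metric on $K^{2g}$. Hyperbolic lengths change by a factor of at most $e^{2d_T}$, so $\gamma\in\Gamma$ is given, up to signs, by words of length at most $e^{C|\gamma|}$. Hence
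\begin{equation}\label{2.1}
\mbox{$\gamma$ is induced by a smooth self-map of $K^{2g}$ of $C^2$ norm at most $e^{C|\gamma|}$.}
\end{equation}
Here and below, $C$ denotes a constant which may change from line to line.

\section{The Teichm\"uller flow}

\noindent{\em 3.1 Background}

Let $Q$ be the bundle of unit area quadratic differentials over $\T$. A point $q\in Q$ is a filling pair $(\xi^-,\xi^+)$ of measured laminations with $i(\xi^-,\xi^+)=1$, and both have extremal length $1$ at the base point of $q$. The geodesic flow is $g_t(\xi^-,\xi^+)=(e^{-t}\xi^-,e^t\xi^+)$. We write $[\xi]$ for a projective class, and regard functions on $\T$ as functions on $Q$.

Thurston measure on $\ML$ is homogeneous of degree $n$, and its square induces the Masur--Veech measure $\mu$ on $Q$. In the local coordinates given by $[\xi^-]$, $[\xi^+]$ and time, $\mu$ has a continuous positive density with respect to a product measure. We use the following facts.

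\begin{enumerate}
\item[(F1)] The measure $\mu$ is $SL_2(\mathbb R)$-invariant and finite on $Q/\Gamma$, where $g_t$ is mixing [Ma2,V]. The distance to $\Gamma o$ is integrable [Ma3].
\item[(F2)] The set of $q$ with given $[\xi^-]$ projects homeomorphically onto $\T$ [HM]. The projection is real analytic on the principal stratum. So, given $[\xi^-]$, the base point of $q$ has an absolutely continuous distribution.
\item[(F3)] For almost every $q$, and every $q'$ with the same $\xi^+$, the geodesics $g_tq$ and $g_tq'$ are asymptotic as $t\to+\infty$ ([Ma1], Theorem 2). The same holds for $\xi^-$ as $t\to-\infty$.
\item[(F4)] At most $Ce^{nR}$ elements of $\Gamma$ have $|\gamma|\le R$ [ABEM].
\end{enumerate}

Triangulate $\T/\Gamma$ by small simplices, and lift each as close to $o$ as possible. This gives a fundamental domain with null boundary. Let $\Omega\subset Q$ be the set above it, which we identify with $Q/\Gamma$. Normalize $P=\mu|_\Omega$ to be a probability measure, with expectation $\E$. It is $SO(2)$-invariant, and $\tau(q)=d_T(o,q)$ is integrable on $\Omega$.

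Define $\phi_t(q)\in\Gamma$ by $g_tq\in\phi_t(q)\Omega$, and put $\gamma_{s,t}=\phi_t^{-1}\phi_s$. These increments are stationary, and
\begin{equation}\label{3.1}
|\gamma_{s,t}|\le 1+|t-s|+\tau\circ g_s+\tau\circ g_t .
\end{equation}
Let $\sigma_t$ be the law of $\gamma_{0,t}$. Reversing geodesics shows that $\sigma_t$ is symmetric. Since $\partial\Omega$ is null, (F3) shows that $\phi_t(q)$ agrees with a function of $\xi^\pm(q)$ with probability tending to $1$ as $t\to\pm\infty$.

\medskip
\noindent{\em 3.2 Dependence between increments}

We write $\Ent$ for Shannon entropy and $I$ for mutual information.

\begin{lemma}\label{l3.1}
We have $|\Ent(\sigma_t)-nt|\le C$. Consequently there is a constant $C_0$ such that $I(\gamma_{0,s},\gamma_{s,t};\gamma_{t,T})\le C_0$ whenever $0\le s\le t\le T$.
\end{lemma}
\Proof Let $i$ and $j$ be the integer parts of $\tau$ and $\tau\circ g_t$. They have finite mean, hence finite entropy. Given $i$ and $j$, the element $\gamma_{0,t}$ takes at most $Ce^{n(t+i+j)}$ values, by (F4). This gives the upper bound.

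Given $i$, $j$ and $\phi_t$, the lamination $\xi^-$ has extremal length at most $Ce^{2i}$ at $o$, and $\xi^+$ has extremal length at most $Ce^{2(j-t)}$ at $\phi_to$. So each value of $(i,j,\phi_t)$ has probability at most $Ce^{n(i+j-t)}$. This gives the lower bound. The last assertion follows because the three increments determine $\gamma_{0,T}$. $\square$

\medskip
We use bounds on mutual information through Markov's inequality, in the following form.
\begin{quote}
$(*)$ For each $\eta>0$ there is a $\kappa$ with this property: if $I(U;V)\le C_0+1$, then outside an event of probability $\eta$ the joint law of $U$ and $V$ is at most $\kappa$ times the product of their laws.
\end{quote}

\begin{lemma}\label{l3.2}
Let $v$ be a vector in a unitary representation $\mathcal H$ of $\Gamma$ with no nonzero invariant vector, and let $\psi_0,\psi_1\in L^\infty(\Omega)$. Then $\|\E[\psi_0\,(\psi_1\circ g_t)\,\phi_tv]\|\to0$ as $t\to\infty$.
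\end{lemma}
\Proof The group $SL_2(\mathbb R)$ acts on the space $L^2(\Omega;\mathcal H)$ of equivariant maps $Q\to\mathcal H$. For $\psi\in C_c(Q/\Gamma)$ and $v'\in\mathcal H$, the projection of $\psi\otimes v'$ onto the $g_t$-invariant vectors is the limit of $S^{-1}\int_0^S\psi(g_tq)\phi_t(q)v'\,dt$, both as $S\to+\infty$ and as $S\to-\infty$. By (F3) it depends only on $[\xi^+]$, and also only on $[\xi^-]$. It is therefore constant, and so zero. Thus there are no invariant vectors, and matrix coefficients decay by the Howe--Moore theorem.

The projection of $g_tF$ onto the character $\chi$ of $SO(2)$ has squared norm $\int\bar\chi(k)(g_t^{-1}kg_tF,F)\,dk$, which tends to $0$. Taking $F=\psi_1\otimes v$ proves the lemma when $\psi_0$ is an $SO(2)$-eigenfunction. Such functions span a dense subspace of $L^2(\Omega)$. $\square$

\medskip
\noindent{\em 3.3 Growth of functions along geodesics}

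For a smooth function $u$ on $\T$, let $\Delta u(q)$ be its Laplacian along the Teichm\"uller disc of $q$, at the base point. The discs have curvature $-4$, so Green's formula and the rotation invariance of $P$ give
\begin{equation}\label{3.2}
\E[u(g_Sq)-u(q)]=\frac12\int_0^S\E[\Delta u(g_tq)]\,dt+O(\sup|\Delta u|).
\end{equation}

Let $\mathcal L$ be the compact space of functions on $\T$ with a fixed bound on their Lipschitz constant, taken modulo constants. Given $w_k=(z_k,u_k)\in M\times\mathcal L$ and $S_k\to\infty$, define
\[
\lambda^k_q=\frac1{S_k}\int_0^{S_k}\delta_{\phi_{-t}(q)w_k}\,dt .
\]
Then $\lambda^k_q\,dP(q)$ is the law of $\phi_t^{-1}(g_tq,w_k)$ for $t$ uniform in $[0,S_k]$. By (F3),
\begin{quote}
$(**)$ the family $\lambda^k_q$ differs from a family depending only on $[\xi^-]$ by an amount which tends to $0$ in mean total variation.
\end{quote}
After passing to a subsequence, we obtain a {\em limit measure} $\lambda_q\,d\mu(q)$ on $Q\times M\times\mathcal L$. It is invariant under $\Gamma$ and $g_t$, and $\lambda_q$ depends only on $[\xi^-]$.

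\begin{lemma}\label{l3.3}
{\rm (a)} If $S_k^{-1}\int_0^{S_k}\E|\frac d{dt}u_k(g_tq)|\,dt\to0$, then the limit measure is carried by the constant function.

{\rm (b)} Let $M'\subset M$ be open and invariant, and suppose that the limit measures are carried by $M'$ whenever the $z_k$ stay in a compact subset of $M'$. Let $\mathcal U\subset M'\times\mathcal L$ be invariant, and write $\chi_S=(u(g_Sq)-u(q))/S$. Suppose that $\E\chi_S\ge c-o(1)$ as $S\to\infty$, uniformly for $(z,u)\in\mathcal U$ with $z$ in any compact subset of $M'$. Then $\E(c-\chi_S)_+\to0$, with the same uniformity.
\end{lemma}
\Proof (a) For almost every $([\xi^-],u)$, the function $u$ is constant on almost every geodesic issuing from $[\xi^-]$. The constants agree by (F3), and these geodesics are dense in $\T$ by (F2).

(b) Consider the limit measure of any sequence in the stated range. For almost every $(z,u)$ we still have $\liminf\E\chi_S\ge c$. By Birkhoff's theorem the limits $\chi^\pm$ of $\chi_S$ as $S\to\pm\infty$ exist and agree almost everywhere. By (F3), $\chi^\pm$ depends only on $u$ and $[\xi^\pm]$. Since $\lambda_q$ does not depend on $[\xi^+]$, it follows that $\chi^+$ depends only on $u$. Hence $\chi^+\ge c$.

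So for large $L$ the function $(c-\chi_L)_+$ has small mean for the limit measure, and then also for $\lambda^k_q\,dP$ with $k$ large. Up to $O(L/S_k)$, the quantity $\chi_{S_k}$ is the average of $\chi_L$ along the geodesic. The claim follows by convexity. $\square$

\section{Hodge metrics}

For $z\in M$ and $x\in\T$, the space $H^1(\Sigma;\ad z)$ carries the $L^2$ norm $|\cdot|_x$ of harmonic forms and a complex structure $J$. For $z\in M^\circ$ this space is $T_zM$, and the norm is compatible with the symplectic form. We have $|D\gamma\,v|_o=|v|_{\gamma^{-1}o}$.

Let $V$ be the holomorphic bundle $\ad z\otimes\mathbb C$, with its invariant bilinear form $(\cdot,\cdot)$, and let $K_x$ be the canonical bundle. A class $v$ is determined by its $(1,0)$ part $\omega\in H^0(V\otimes K_x)$.

For $q$ based at $x$, define a symmetric operator $A_q$ by $\frac d{dt}|v|^2_{g_tq}=-2A_qv\cdot v$ at $t=0$, where the dot is the Hodge inner product at $x$. The standard variational formula (see [F,Hi]) is
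\begin{equation}\label{4.1}
A_qv\cdot v'={\rm const}\cdot{\rm Re}\int_\Sigma(\omega,\omega')\,\bar q/|q| .
\end{equation}
We have $\|A_q\|_{\rm op}\le1$ and $A_qJ=-JA_q$. The operator $JA_q$ corresponds to a perpendicular direction in the Teichm\"uller disc.

For a function $\Phi$ of an inner product, let $\partial_A^k\Phi$ be its $k$th derivative along the geodesic $t\mapsto e^{-2tA}v\cdot v$ in the space of inner products. The period map is a holomorphic map to Siegel space, which is totally geodesic in that space. Therefore
\begin{equation}\label{4.2}
\Delta\Phi(q)=\partial_A^2\Phi+\partial_{JA}^2\Phi,\qquad A=A_q .
\end{equation}
For a unit vector $v$ one has $\partial_A^2\log|v|=2|Av|^2-2(Av\cdot v)^2$. This gives Forni's inequality
\begin{equation}\label{4.3}
2|A_qv|^2\le\Delta\log|v|\le4|A_qv|^2 .
\end{equation}

\begin{lemma}\label{l4.1}
The constant function is not a limit in $\mathcal L$ of functions $x\mapsto\log|v|_x$ with $z\in M$ and $0\ne v\in H^1(\Sigma;\ad z)$.
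\end{lemma}
\Proof Suppose that $\log|v_k|\to0$ locally uniformly. The Levi forms are nonnegative and tend weakly to $0$, so they tend to $0$ in $L^1_{\rm loc}$. After passing to a subsequence, (\ref{4.3}) gives a point $x$ at which $\max_q|A_qv_k|\to0$. By (\ref{4.1}), $(\omega_k,\omega')\to0$ uniformly for unit vectors $\omega'\in H^0(V_k\otimes K_x)$.

We may assume that the flat connections converge smoothly, and that the spaces $H^0(V_k\otimes K_x)$ converge to a subspace $U\subset H^0(V\otimes K_x)$. Then $\dim U\ge3g-3$, and $(\omega,U)=0$ for some $0\ne\omega\in U$. The section $\omega$ generates an isotropic line subbundle $N\subset V$, and $U\subset H^0(N^\perp\otimes K_x)$. Since $\deg N\le0$ and $\deg N^\perp/N=0$, we get $\dim U\le2g$. This is impossible for $g\ge4$.

For $g=3$ it forces $N$ to be trivial. Then $V$ has an isotropic parallel section, so the limit connection on $V$ is trivial, and $U=H^0(K_x)\otimes\mathfrak b$ for a Borel subalgebra $\mathfrak b$. The $V_k$ are nontrivial, since $\dim U=6$. In Coulomb gauge their connections are $d+t_ka_k$, where $t_k\to0$ and $a_k$ tends to a nonzero harmonic form $a$. Integrating the equation $d\omega'+t_k[a_k\wedge\omega']=0$ over $\Sigma$ and passing to the limit gives $\int[a\wedge\omega']=0$ for all $\omega'\in U$. Thus the coefficients of $a^{0,1}$ centralize $\mathfrak b$. Hence $a=0$, a contradiction. $\square$

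\begin{prop}\label{p4.2}
There is $c_0>0$ such that, uniformly for $z\in M$ and $0\ne v\in H^1(\Sigma;\ad z)$, as $S\to\infty$,
\[
\sigma_S\{\gamma:|D\gamma\,v|_o<e^{c_0S}|v|_o\}\to0,\qquad\frac1S\int_0^S\E\tr A_{g_tq}^2\,dt\ge c_0-o(1).
\]
\end{prop}
\Proof Take $u=\log|v|$. If $\E\chi_{S_k}\le o(1)$ along some sequence, then (\ref{3.2}) and (\ref{4.3}) give the hypothesis of Lemma \ref{l3.3}(a). This contradicts Lemma \ref{l4.1}. So there is $c_0>0$ with $\E\chi_S\ge2c_0$ for all $u$ and all large $S$. The first claim follows from Lemma \ref{l3.3}(b) with $M'=M$. The second follows from (\ref{3.2}) and (\ref{4.3}). $\square$

\medskip
Let $\mathcal O$ be the set of $(x,z)\in\T\times M^\circ$ for which the only symmetric operators on $T_zM$ commuting with all the $A_q$ based at $x$ are the scalars. This set is open.

\begin{lemma}\label{l4.3}
If $z\notin Z$, then $(x,z)\in\mathcal O$ for almost every $x$.
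\end{lemma}
\Proof The condition is the nonvanishing of a minor which is real analytic in $x$. The set of $z$ for which it fails at every $x$ is closed in $M^\circ$ and invariant. By Theorem \ref{t2}(b) it suffices to show that $\mathcal O$ is nonempty.

Let $x$ be nonhyperelliptic, and let $z\notin Z$ correspond to a general stable bundle $E$. Then $V={\rm End}_0E$ is stable, and every line subbundle of $E$ has degree at most $\frac12\deg E-1$ [LN].

Suppose that $0\ne f\in H^0(V(p))$ for some $p\in\Sigma$. Then $\det f$ is a function with at most a double pole, so it is constant. Subtracting an eigenvalue gives a map $E\to E(p)$ of rank one. Its kernel and image determine two line subbundles of $E$ whose degrees add up to at least $\deg E-1$, which is impossible. By Serre duality, $V\otimes K_x$ is globally generated. In particular the $A_q$ have no common kernel.

Now suppose that $W$ and $W^\perp$ are nonzero subspaces preserved by all $A_q$. Then $W=\sum_qA_qW$ is a complex subspace. By (\ref{4.1}), the sections in $W$ and in $W^\perp$ are pointwise orthogonal. Together they span each fibre of $V\otimes K_x$, so they generate complementary subbundles. This contradicts the stability of $V$. $\square$

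\section{Separation of orbits}

The next argument uses a height function in the manner of [EM].

\begin{prop}\label{p5.1}
There is $a>0$ with the following property. For each $\eta>0$ there are a constant $C_\eta$ and measures $\sigma'_T\le\sigma_T$ of mass at least $1-\eta$ such that
\[
\sigma'_T\{\gamma:\ d(\gamma z,\gamma z')<\delta\ \mbox{ or }\ d(\gamma z,M^{ab})<\delta\}\le C_\eta\delta^a
\]
for all $z\in M^\circ$, $z'\ne z$, $\delta>0$ and $T\ge T_0(z,z')$. The function $T_0$ is locally bounded.
\end{prop}
\Proof {\em Step 1.} Let $f_0,f_1,f_2$ be minus the logarithms of the distances from $z$ to the central representations, to $M^{ab}$, and to $z'$ respectively. (For $\beta=-1$ only $f_2$ is present.) By (\ref{2.1}), $\gamma$ changes each of them by at most $C|\gamma|$.

Put $c=c_0/2$. We claim that for large $S$, the function $f_i$ drops by at least $cS$ with $\sigma_S$-probability as near $1$ as we wish, provided that $f_i$ is large enough in terms of $S$ and, if $i>0$, of an upper bound for $f_{i-1}$.

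Indeed, by compactness it suffices to check the claim for the linearized action on cocycles, modulo the tangent space to the relevant submanifold of $K^{2g}$. This submanifold is a central point, the manifold of noncentral abelian representations, or an irreducible $K$-orbit. The quotient is $H^1(\Sigma;\ad y)$ in the first and last cases. In the second it is the summand with coefficients in the root plane. The quotient norm from $K^{2g}$ is comparable to the Hodge norm, uniformly in $y$: a harmonic form has uniformly bounded periods, and a partition of unity represents a cocycle by a closed form of comparable size. So the claim follows from Proposition \ref{p4.2}.

Set
\[
h=(f_2)_++K_1(f_1-F_1)_++K_0(f_0-F_0)_+ .
\]
Choose $K_1$ and then $K_0$, independently of $S$, so that when $|\gamma|\le2S$ a drop of $cS$ inside either of the last two brackets outweighs any rise in the preceding terms by at least $cS$. Next choose $F_0$ so that the claim applies to $f_0$ when $f_0\ge F_0-2CS$. Then choose $F_1$ so that it applies to $f_1$ when $f_1\ge F_1-2CS$ and $f_0\le F_0+cS$.

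We conclude that for each $\eta_0>0$ and all large $S$ there are $h$ and $F$ such that
\[
h\ge F\quad\Longrightarrow\quad\sigma_S\{\gamma:h\circ\gamma>h-cS\}\le\eta_0 .
\]
Moreover $|h\circ\gamma-h|\le C_1|\gamma|$, with $C_1$ independent of $S$.

{\em Step 2.} Let $\gamma_j=\gamma_{(j-1)S,jS}$ and $N=\lfloor T/S\rfloor$, and put
\[
L_j=\log\frac{P(\gamma_j\mid\gamma_{j-1},\gamma_{j-2},\dots)}{\sigma_S(\gamma_j)} .
\]
By Lemma \ref{l3.1} the process $(\gamma_j)$ has entropy rate at least $nS$. Using that lemma again, together with (\ref{3.1}), we see that $L_j$ and $(|\gamma_j|-S)_+$ have means less than a constant $C_2$ independent of $S$.

Let $G$ be the event that $|\gamma_{NS,T}|\le\Lambda$ and that, for every $k\ge1$, the sums of each of these two sequences over $N-k<j\le N$ are at most $C_2k+\Lambda$. By Birkhoff's theorem and stationarity, $P(G)\ge1-\eta$ for some $\Lambda$ independent of $T$. Let $\sigma'_T$ be the image of $P|_G$ under $\gamma_{0,T}$.

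Write $h_j=h(\gamma_{0,jS}z,\gamma_{0,jS}z')$, and assume that $N\ge h_0$. Call the step $j$ {\em bad} if $h_{j-1}\ge F$ and $h_j>h_{j-1}-cS$. Let $k\ge1$ be least with $h_{N-k}<F$, or $k=N$ if there is no such index. If $b$ of the last $k$ steps are bad, then on $G$
\[
h_N\le F+k+C_1\bigl((b+1)S+C_2k+\Lambda\bigr)-cS(k-b-1).
\]
Take $S$ with $1+C_1C_2\le cS/2$. If $h_N\ge R$ and $R$ is large, it follows that
\[
b\ge\theta k\quad\mbox{with }\theta=\frac{c}{2(C_1+c)},\qquad\mbox{and}\qquad k\ge\frac R{2(C_1+c)S}.
\]

Given the earlier steps, the law of the last $k$ steps is at most $e^{C_2k+\Lambda}\sigma_S^{\otimes k}$ on $G$. So the probability that $G$ occurs with at least $\theta k$ of them bad is at most $e^{C_2k+\Lambda}2^k\eta_0^{\theta k}$. We choose $\eta_0$, before $S$, so that this is at most $e^{\Lambda-k}$. Summing over $k$ gives an exponential tail for $h_N$ on $G$, which proves the proposition. $\square$

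\begin{corollary}\label{c5.2}
For each $\eta>0$ there is a compact set $M_\eta\subset M-Z$ such that $\sigma_T\{\gamma:\gamma z\in M_\eta\}\ge1-\eta$ for all large $T$, uniformly for $z$ in any compact subset of $M-Z$.
\end{corollary}
\Proof Apply the proposition with $z'$ equal to each polyhedral point, and to each image of $z$ under a nontrivial sign. $\square$

\medskip
From now on fix $\rho\in M-Z$. Put $z_T=\gamma_{0,T}\rho$, and let $\nu_T$ be its law.

\begin{definition}
An {\em $(\alpha,r)$-set} is a subset of $M$ covered by at most $e^{\alpha r}$ balls of radius $e^{-r}$. The number $\alpha>0$ is {\em admissible} if
\[
\lim_{r\to\infty}\ \limsup_{T\to\infty}\ \sup\{\nu_T(E):E\mbox{ is an $(\alpha,r)$-set}\}=0 .
\]
\end{definition}

By Lemma \ref{l3.1} and $(*)$, we may prove admissibility with $\nu_T$ replaced by $\sigma_{T-t}*\nu_t$, where $t\le T$ may depend on $r$ and $T$.

\begin{prop}\label{p5.4}
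Every $\alpha\in(0,a)$ is admissible.
\end{prop}
\Proof The orbit $\Gamma\rho$ is infinite, so Lemma \ref{l3.2} for $\ell^2(\Gamma\rho)$ and the symmetry of $\sigma_t$ give $\|\nu_t\|_{\ell^2}\to0$. Given $r$, fix $t$ with $\|\nu_t\|^2_{\ell^2}\le e^{-ar}$. For an $(\alpha,r)$-set $E$, the Cauchy--Schwarz inequality gives
\[
(\sigma'_{T-t}*\nu_t)(E)^2\le e^{\alpha r}\sum_{z,z'}\nu_t(z)\nu_t(z')\,\sigma'_{T-t}\{\gamma:d(\gamma z,\gamma z')<3e^{-r}\}.
\]
By Proposition \ref{p5.1}, the upper limit of the right side as $T\to\infty$ is at most $(1+3^aC_\eta)e^{(\alpha-a)r}$. Now let $r\to\infty$ and then $\eta\to0$. $\square$

\section{The Gaussian energy of a measure}

\noindent{\em 6.1 Variation of the inner product}

Fix $0<\alpha<n$ and $0<\epsilon\le1$, and put $p=1+\epsilon$. Let $\nu$ be a nonzero positive measure with bounded density and compact support on a Euclidean space of dimension $n$. Let $w_s$ be the density of its convolution with the Gaussian of covariance $e^{-2s}$. Define
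\[
\En_\nu=\int_{-\infty}^\infty e^{-\epsilon(n-\alpha)s}\int w_s(y)^p\,dy\,ds,\qquad\Psi_\nu=-\frac1\epsilon\log\En_\nu .
\]
The integral converges at both ends. We regard $\En_\nu$ and $\Psi_\nu$ as functions of the inner product, with the volume $dy$ held fixed.

Let $\av{\cdot}$ denote the mean over $(s,y)$ for the probability measure proportional to the integrand. Take derivatives in the scaled variable $e^sy$, and set
\[
b=\nabla\log w_s,\qquad H=\nabla^2\log w_s .
\]
Let $H_0$ be the traceless part of $H$. Matrix norms in this section are Hilbert--Schmidt norms.

\begin{prop}\label{p6.1}
Let $A$ be symmetric and traceless, with $\|A\|_{\rm op}\le1$. Then
\[
\partial_A\Psi_\nu=-\av{\tr AH},\qquad\partial_A^2\Psi_\nu=p\av{\|[A,H]\|^2}+\epsilon\av{\tr AH}^2+\epsilon R_A,
\]
where
\[
R_A=\frac{\alpha(n-\alpha)}n\tr A^2+O\bigl(\epsilon+\av{\|H_0\|^2}^{1/2}\bigr).
\]
The implied constant, and each moment of $b$ and $H$, is bounded independently of $\nu$ and $\epsilon$.
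\end{prop}
\Proof We first work at a fixed $s$, which we scale to $0$. Write $w=\nu*G$, where $G$ is the standard Gaussian. Put $F=\int w^p$, and let $\av{\cdot}_s$ be the mean for $w^p\,dy/F$.

For $k\ge2$, Jensen's inequality bounds $|b|^k$ and $\|H\|^{k/2}$ by a constant times $1+(\nu*|y|^kG)/w$. Since $|y|^kG\le C_k\,G*G$, the inequalities of H\"older and Young give
\[
\int w^\epsilon\,(\nu*|y|^kG)\le C_k\|w\|_p^\epsilon\,\|w*G\|_p\le C_kF .
\]
This bounds the moments uniformly in $s$, and justifies the integrations by parts which follow.

For a vector field $Y$ put $\mathcal DY={\rm div}\,Y+p\,b\cdot Y$, so that $\av{\varphi\,\mathcal DY}_s=-\av{Y\cdot\nabla\varphi}_s$. For any symmetric $A$ put
\[
\ell=Ab\cdot b,\qquad e=\mathcal D(Ab)=\tr AH+p\ell .
\]
Integration by parts gives
\begin{equation}\label{6.1}
\av{e}_s=0,\qquad\av{e\ell}_s=-2\av{H(Ab,Ab)}_s,\qquad\av{e^2}_s=\av{\tr AHAH-pH(Ab,Ab)}_s .
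\end{equation}

Along the geodesic defining $\partial_A$, the covariance is multiplied by $e^{2tA}$. So with $L_A=\tr(A\nabla^2)$ we have $\partial_Aw=L_Aw$ and $\partial_A^2w=L_A^2w+2L_{A^2}w$. Also
\[
L_Aw=(e-\epsilon\ell)\,w,\qquad L_A(w^\epsilon)=\epsilon(e-\ell)\,w^\epsilon .
\]
It follows that $\partial_AF=\epsilon F\av{\tr AH}_s$, which gives the formula for $\partial_A\Psi_\nu$. Next, using (\ref{6.1}) in the last line,
\begin{align}
\partial_A^2F&=p\epsilon\int w^{p-2}(L_Aw)^2+p\int L_A(w^\epsilon)\,L_Aw+2\,\partial_{A^2}F\nonumber\\
&=p\epsilon F\av{(e-\epsilon\ell)(2e-p\ell)+\tfrac2p\tr A^2H}_s\nonumber\\
&=p\epsilon F\av{2\tr AHAH+\tfrac2p\tr A^2H+\epsilon\bigl(4H(Ab,Ab)+p\ell^2\bigr)}_s .\label{6.2}
\end{align}

Now let $s$ vary. Differentiation in the direction of the identity matrix is $-\partial_s$, which multiplies an integral against $e^{-\epsilon(n-\alpha)s}ds$ by $-\epsilon(n-\alpha)$. Applying this to $F$ gives
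\begin{equation}\label{6.3}
\av{\tr H}=-(n-\alpha).
\end{equation}
Apply it to $\partial_BF$, and polarize (\ref{6.2}) in the identity and $B$. This gives
\begin{equation}\label{6.4}
\av{2\tr BH^2+\tfrac2p\tr BH}=-\epsilon\av{\tfrac{n-\alpha}p\tr BH+4H(b,Bb)+p|b|^2\,Bb\cdot b}.
\end{equation}
Since $\|[A,H]\|^2=2\tr A^2H^2-2\tr AHAH$, equations (\ref{6.2}) and (\ref{6.4}) with $B=A^2$ give the formula for $\partial_A^2\Psi_\nu$, with
\[
R_A=p\av{\tfrac{n-\alpha}p\tr A^2H+4H(b,A^2b)-4H(Ab,Ab)+p|b|^2|Ab|^2-p\ell^2}.
\]

It remains to estimate $R_A$ when $\tr A=0$. Write $H=H_0-\vartheta$ with $\vartheta$ scalar, and let $\approx$ denote equality up to the stated error. By (\ref{6.3}), and (\ref{6.4}) with $B$ the identity,
\[
\av{\vartheta^2}\approx\av{\vartheta}=\frac{n-\alpha}n .
\]
Put $v=\av{\vartheta|Ab|^2}$. The second identity in (\ref{6.1}) gives $\av{\ell^2}\approx2v$, and the third gives $\av{\ell^2}\approx\av{\vartheta^2}\tr A^2+v$. Hence $v\approx\av{\vartheta}\tr A^2$. Finally $\av{\mathcal D(|Ab|^2b)}=0$ gives $\av{|b|^2|Ab|^2}\approx(n+2)v$. Therefore
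\[
R_A\approx-(n-\alpha)\av{\vartheta}\tr A^2+nv\approx\alpha\av{\vartheta}\tr A^2 .\qquad\square
\]

\medskip
\noindent{\em 6.2 Decay along Teichm\"uller geodesics}

When $\nu$ lives on $T_zM$, the Hodge metrics make $\En_\nu$ and $\Psi_\nu$ into functions on $\T$. The $\Psi_\nu$ are uniformly Lipschitz, and $\En_\nu(\gamma^{-1}o)=\En_{D\gamma_*\nu}(o)$.

\begin{prop}\label{p6.2}
For each $\alpha\in(0,n)$ there are $\epsilon,c>0$ such that
\[
\sigma_S\{\gamma:\En_{D\gamma_*\nu}(o)>e^{-cS}\En_\nu(o)\}\to0\qquad(S\to\infty),
\]
uniformly for $z$ in any compact subset of $M-Z$ and for all $\nu$ on $T_zM$.
\end{prop}
\Proof Put $c_1=c_0\alpha(n-\alpha)/n$. By Corollary \ref{c5.2}, Lemma \ref{l3.3}(b) is available with $M'=M-Z$. So it suffices to find one $\epsilon$ for which the functions $\Psi_\nu$ satisfy its hypothesis with constant $c_1\epsilon/2$.

Suppose there is none. Then there are $\epsilon_k\to0$, pairs $(z_k,u_k)$ with $u_k=\Psi_{\nu_k}$, and times $S_k$ with $\E\chi_{S_k}\le c_1\epsilon_k/2$. For each $k$ we may take $S_k$ as large as we like, with $z_k$ in a compact set depending only on $k$. We take it so large that $\epsilon_kS_k\to\infty$ and, by Corollary \ref{c5.2}, that the limit measure is carried by $M-Z$. By (\ref{3.2}),
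\begin{equation}\label{6.5}
\iint\Delta u(q)\,d\lambda^k_q\,dP\le(c_1+o(1))\epsilon_k .
\end{equation}

Put $\mathcal K_u(q)=\av{\|[A_q,H]\|^2+\|[JA_q,H]\|^2}$. By (\ref{4.2}) and Proposition \ref{p6.1}, $\Delta u=\mathcal K_u+O(\epsilon_k)$. So $\mathcal K_u(q)\to0$ in mean. Since $2A=[JA,J]$, we have
\[
2\tr AH=\tr\bigl(J[H,JA]\bigr).
\]
Thus the derivative of $u$ along the geodesic also tends to $0$ in mean. By Lemma \ref{l3.3}(a), $u$ tends in probability to the constant function.

Let $\mathcal K^*_u(x)$ be the maximum of $\mathcal K_u$ over all directions at $x$. The Levi form of $u$ tends weakly to $0$, and it differs by $O(\epsilon_k)$ from the nonnegative Hermitian form $\mathcal K_u$. Hence $\mathcal K^*_u\to0$ in $L^1_{\rm loc}(\T)$, in probability.

Let $x$ be the base point of $q$. By $(**)$ we may assume that $(z,u)$ and $q$ are independent given $[\xi^-]$. By (F2) the conditional law of $x$ is absolutely continuous, and it does not depend on $k$. It follows that $\mathcal K^*_u(x)\to0$ in probability.

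For the same reason, Lemma \ref{l4.3} shows that $(x,z)\in\mathcal O$ almost surely for the limit measure. On a compact subset of $\mathcal O$ we have $\av{\|H_0\|^2}\le C\mathcal K^*_u(x)$. Therefore $\av{\|H_0\|^2}\to0$ in probability, and hence in mean. Propositions \ref{p6.1} and \ref{p4.2} now give
\[
\iint\Delta u(q)\,d\lambda^k_q\,dP\ge\epsilon_k\iint(R_{A_q}+R_{JA_q})\,d\lambda^k_q\,dP\ge(2c_1-o(1))\epsilon_k .
\]
This contradicts (\ref{6.5}). $\square$

\section{Growth of dimension}

\begin{prop}\label{p7}
Every $\alpha\in(0,n)$ is admissible.
\end{prop}
\Proof Let $\alpha$ be the supremum of the admissible numbers. It is positive by Proposition \ref{p5.4}. Suppose that $\alpha<n$, and take $\epsilon$ and $c$ from Proposition \ref{p6.2}. Let $\theta>0$ be small in terms of the constant in (\ref{2.1}), and let $\delta>0$ be small in terms of $c\theta$. We shall show that $\alpha'=\alpha+c\theta/4$ is admissible, which is a contradiction.

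Fix $\eta>0$. Take $r$ large, $S=\theta r$, and then $T$ large. Restrict $\nu_{T-S}$ to $M_\eta$. At each of the boundedly many scales $s\in\delta r\mathbb N$ with $0<s\le2r$, delete the centres of those balls of radius $e^{-s}$ which have mass above $e^{-(\alpha-\delta)s}$. These centres form an $(\alpha-\delta/2,s)$-set, so they have small mass. We are left with a measure $\nu\le\nu_{T-S}$ of mass at least $1-2\eta$, such that
\begin{equation}\label{7.1}
\nu(B(y,e^{-s}))\le e^{C\delta r-\alpha s}\qquad(y\in M,\ 0\le s\le2r).
\end{equation}

Cut $M_\eta$ into cells of diameter at most $e^{-3r/4}$, so that any ball of that radius meets boundedly many. Choose a point $z$ in each cell. Lift the restriction of $\nu$ to the cell to $T_zM$ by the exponential map, and convolve it with the uniform probability measure on the ball of radius $e^{-2r}$. Call the result $\nu_z$, and its mass $m_z$.

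By (\ref{7.1}), the densities $w_s$ of $\nu_z$ are at most $Ce^{C\delta r+(n-\alpha)\min(s,2r)}$ for $s\ge0$. For $s\le0$ they are at most $Ce^{ns}$. Since $\int w_s^p\le m_z\sup w_s^\epsilon$, we obtain $\En_{\nu_z}(o)\le m_ze^{cS/2}$.

Say that $\gamma$ is {\em good} for $z$ if
\[
|\gamma|\le2S,\qquad\gamma z\in M_\eta,\qquad\En_{D\gamma_*\nu_z}(o)\le m_ze^{-cS/2}.
\]
By Corollary \ref{c5.2} and Proposition \ref{p6.2}, this has $\sigma_S$-probability at least $1-2\eta$ for each $z$. For such $\gamma$, let $w'_s$ be the densities of $D\gamma_*\nu_z$. Their $L^p$ norms increase with $s$, so
\[
\int(w'_r)^p\le Cm_z\,e^{\epsilon(n-\alpha)r-cS/2}.
\]
By (\ref{2.1}), $\gamma$ differs on the cell from its linearization by at most $e^{CS-3r/2}\le e^{-r}$. The smoothing moves image points by less than $e^{-r}$ as well.

Let $E$ be covered by $N\le e^{\alpha'r}$ balls of radius $e^{-r}$, of which $N_z$ meet the image of the cell under $\gamma$. The mass which the cell sends into $E$ is at most a constant times the integral of $w'_r$ over $N_z$ balls of radius $Ce^{-r}$. By H\"older's inequality it is at most
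\[
C\bigl(N_z^\epsilon\,m_z\,e^{-\epsilon\alpha r-cS/2}\bigr)^{1/p}.
\]
The inverse image of each ball has diameter less than $e^{-3r/4}$, so $\sum_zN_z\le CN$. Summing over the cells for which $\gamma$ is good, and using H\"older's inequality again, we get at most $Ce^{-cS/4p}$. Thus
\[
(\sigma_S*\nu_{T-S})(E)\le4\eta+Ce^{-cS/4p},
\]
and $\alpha'$ is admissible. $\square$

\section{Equidistribution on the moduli space}

The following lemma adapts the essential spectral gap of DeWitt and Dolgopyat [DD]. We let $\sigma_S$ act on $L^2(M,m)$ by averaging.

\begin{lemma}\label{l8}
Let $\chi\in C_c^\infty(M^\circ)$ with $0\le\chi\le1$, and let $\delta>0$. There are $S$ and $C_S$ such that $\|\chi\sigma_S\chi f\|_2\le\delta\|f\|_2+C_S\|f\|_1$ for all $f$.
\end{lemma}
\Proof We may restrict $\sigma_S$ to the finite symmetric set $|\gamma|\le2S$, whose complement has mass tending to $0$. Embed a neighbourhood of the support of $\chi$, with the metric $|\cdot|_o$, in a closed Riemannian manifold. Let $\Lambda$ be the square root of one plus its Laplacian. Put $\mathcal P=\chi\sigma_S\chi$ and $a=k/S$.

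We have
\[
\|\Lambda^{-a}\mathcal P\Lambda^af\|_2^2\le\sum_\gamma\sigma_S(\gamma)\|\Lambda^{-a}\chi\gamma\chi\Lambda^af\|_2^2 .
\]
The right side is the quadratic form of a pseudodifferential operator of order $0$. Identify unit covectors with unit vectors $v$ by the symplectic form. Then the principal symbol is at most
\[
\sum_\gamma\sigma_S(\gamma)\,|D\gamma\,v|_o^{-2a}\le e^{-2c_0k}+o(1)\,e^{4k},
\]
by Proposition \ref{p4.2}. Taking $k$ and then $S$ large, we make the essential norm of $\Lambda^{-a}\mathcal P\Lambda^a$ less than $\delta/2$. The same holds for its adjoint $\Lambda^a\mathcal P\Lambda^{-a}$.

If $\Pi$ is the projection onto sufficiently large eigenvalues of $\Lambda$, the three lines theorem gives $\|\Pi\mathcal P\Pi\|\le\delta/2$. The difference $\mathcal P-\Pi\mathcal P\Pi$ has a smooth kernel, so it is bounded from $L^1$ to $L^2$. $\square$

\begin{theorem}\label{t8}
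Let $g\ge3$ and $\beta=\pm1$, and let $\rho\in M$ have dense holonomy group. Let $F(q,z)$ be a $\Gamma$-invariant function on $Q\times M$, measurable in $q$ and continuous in $z$, with $\sup_z|F|\in L^1(\Omega)$. Then for every bounded measurable $\varphi$ of compact support on $Q$,
\[
\lim_{T\to\infty}\int_Q\varphi(q)\,F(g_Tq,\rho)\,d\mu(q)=\int_Q\varphi\,d\mu\;\int_\Omega\int_MF\,dm\,dP .
\]
\end{theorem}
\Proof By translating $\rho$ we may assume that $\varphi$ is supported on $\Omega$. By approximation and (F1), it suffices to show that
\begin{equation}\label{8.1}
\E[\psi_0\,(\psi_1\circ g_T)\,f(z_T)]\to0
\end{equation}
for $\psi_0,\psi_1\in C_c(Q/\Gamma)$ and $f\in C(M)$, all bounded by $1$, with $\int f\,dm=0$.

Fix $\eta>0$, and take $\kappa$ from $(*)$. Let $\chi$ equal $1$ near $M_\eta$, and take $S$ from Lemma \ref{l8} with $\delta=\eta/\kappa$. We shall take a further parameter $s$ large, and then $T$ large.

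{\em Step 1: smoothing.} Put $r=C's$, with $C'$ large in terms of the constant in (\ref{2.1}). Cover $M_\eta$ by disjoint cells of diameter at most $e^{-r}$ and volume at least $e^{-nr}/C$. Using independent randomness, let $\tilde z_{T-s}$ be uniformly distributed in the cell containing $z_{T-s}$. If there is no such cell, let it have law $m$. For $T-s\le t\le T$ put $\tilde z_t=\gamma_{T-s,t}\tilde z_{T-s}$. By (\ref{2.1}) and (\ref{3.1}), for each such $t$ we have $d(\tilde z_t,z_t)\le e^{-s}$ with probability at least $1-2\eta$.

Let $D_t$ be the relative entropy of the law of $\tilde z_t$ with respect to $m$. For any $\alpha<n$, the cells of $\nu_{T-s}$-mass above $e^{-\alpha r}$ have small total mass, by Proposition \ref{p7}. Hence
\[
\limsup_{T\to\infty}D_{T-s}=o(s)\qquad(s\to\infty).
\]

{\em Step 2: a time at which the density is bounded.} For $t<t'$ and $\gamma=\gamma_{t,t'}$, invariance of $m$ gives
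\begin{equation}\label{8.2}
D_t+I(\tilde z_t;\gamma)=D_{t'}+I(\tilde z_{t'};\gamma),
\end{equation}
since both sides are the relative entropy of $(\gamma,\tilde z_t)$ with respect to $\sigma_{t'-t}\otimes m$. By Lemma \ref{l3.1}, $I(\tilde z_t;\gamma)\le C_0$. So $0\le D_t\le o(s)$ throughout the interval.

Sum (\ref{8.2}) over consecutive steps of length $S$ in $[T-2s/3,T-s/3]$. We find a time $t$ in this range with $I(\tilde z_{t+S};\gamma_{t,t+S})\le C_0+1$.

Let $\varrho$ and $\varrho'$ be the densities of $\tilde z_t$ and $\tilde z_{t+S}$. Apply $(*)$ twice. Outside an event of probability $2\eta$, the density of $(\gamma_{t,t+S},\tilde z_t)$ with respect to $\sigma_S\otimes m$ is at most $\kappa\sqrt{\varrho(z)\varrho'(\gamma z)}$. Both points lie in $\{\chi=1\}$ with probability $1-O(\eta)$. Therefore
\[
P\{\varrho(\tilde z_t)>N\}\le O(\eta)+\kappa\,\bigl\|\chi\sigma_S\chi(1_{\varrho>N}\sqrt\varrho)\bigr\|_2\le O(\eta)+\kappa C_SN^{-1/2}.
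\]
So for some $N$ independent of $s$ and $T$, the law of $\tilde z_t$ is at most $Nm$ outside an event of probability $O(\eta)$.

{\em Step 3: mixing.} Cover all but $\eta$ of $\Omega$ by finitely many disjoint small boxes $B$ in the coordinates $[\xi^-]$, $[\xi^+]$ and time. Let $y\in\Omega$ be the position of the geodesic at time $t$. Its law given $B$ is within $\eta$ of the law obtained by taking independent points $y',y''$ of $B$, and giving $y$ the coordinate $[\xi^+]$ of $y''$ and the other two coordinates of $y'$.

By (F3), after a small shift in time, $y$ is asymptotic to $y'$ in the past and to $y''$ in the future. The times $0$, $T-s$ and $T$ are all at distance at least $s/3$ from $t$. Take the boxes small in terms of $\eta,\psi_0,\psi_1$, and then $s$ large. We may then compute $\psi_0$ and $\tilde z_t$ from $y'$, and $\psi_1\circ g_T$ and $\gamma_{t,T}$ from $y''$, with an error $O(\eta)$ in (\ref{8.1}).

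Averaging over $y''$ first and using Step 2, we bound the absolute value of (\ref{8.1}) by
\[
O(\eta)+N\sum_B\frac1{P(B)}\bigl\|\E[1_B\,(\psi_1\circ g_{T-t})\,\phi_{T-t}f]\bigr\|_{L^2(m)} .
\]
The sum tends to $0$ as $s\to\infty$, by Theorem \ref{t2}(a) and Lemma \ref{l3.2}. Since $\eta$ was arbitrary, (\ref{8.1}) follows. $\square$

\section{Holonomies of closed geodesics}

Let $\mathsf c_0$ be a nonempty finite union of essential closed curves, not necessarily simple. Let $f\in C(X)$ be invariant under the stabilizer of $\mathsf c_0$ in $\Mod$. For $\mathsf c=\gamma\mathsf c_0$ put $f_{\mathsf c}(z)=f(\gamma^{-1}z)$. Fix a hyperbolic metric on $\Sigma$, and let $\mathcal C_L$ be the set of $\mathsf c\in\Mod\cdot\mathsf c_0$ of geodesic length at most $L$.

We use Mirzakhani's theorem [Mi] in the form given in [ES], Theorem 8.1. It states that on the space of geodesic currents, the measures $L^{-n}\sum_{\mathsf c}\delta_{\mathsf c/L}$ converge to a positive multiple of Thurston measure.

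\begin{theorem}\label{t9}
Let $g\ge3$ and $\beta=\pm1$, and let $\rho$ have dense holonomy group. Then
\[
\lim_{L\to\infty}\frac1{|\mathcal C_L|}\sum_{\mathsf c\in\mathcal C_L}f_{\mathsf c}(\rho)=\int f\,dm .
\]
In particular, if $\mathsf c_0$ fills $\Sigma$, the points $\gamma^{-1}\rho$ with $\gamma\mathsf c_0\in\mathcal C_L$ become equidistributed in $(X,m)$.
\end{theorem}
\Proof We may assume that $\int f\,dm=0$. By Mirzakhani's theorem and a partition of unity, it suffices to prove that
\begin{equation}\label{9.1}
L^{-n}\sum_{\mathsf c}\varphi(\mathsf c/L)\,f_{\mathsf c}(\rho)\to0
\end{equation}
for continuous $\varphi\ge0$ supported near a given nonzero point of $\ML$. Choose a compact set $U\subset\ML$ of positive measure, each point of which forms a filling pair with each lamination in the support of $\varphi$.

Fix $\delta>0$. For a maximal uniquely ergodic lamination $\eta$, set
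\[
B(\eta,\mathsf c)=\{\xi\in\ML:\ i(\xi,\mathsf c)<R,\ \ e^{-\delta}<i(\eta,\xi)/i(\eta,\mathsf c)<e^\delta\}.
\]
This set is open and depends only on $[\eta]$ and $\mathsf c$. It is bounded, because $\eta$ and $\mathsf c$ together fill. It is nonempty for a suitable constant $R$. Indeed, if $\mathsf a_1,\dots,\mathsf a_k$ are simple curves which fill, then $i(\eta,\mathsf c_0)\le C\max_ji(\eta,\mathsf a_j)$, so $B(\eta,\mathsf c_0)$ contains a bounded multiple of some $\mathsf a_j$. Define the $\Mod$-invariant function
\[
F(q,z)=\sum_{\mathsf c}\frac{1_{B(\xi^-,\mathsf c)}(\xi^+)}{{\rm vol}\,B(\xi^-,\mathsf c)}\,f_{\mathsf c}(z).
\]

Put $q(\eta,\xi)=(\eta/i(\eta,\xi),\xi)$, so that $g_{\log L}\,q(\eta,\xi)=q(\eta,L\xi)$. Then
\begin{equation}\label{9.2}
\int_U\!\int\varphi(\xi)F(g_{\log L}\,q(\eta,\xi),\rho)\,d\xi\,d\eta=\int_UL^{-n}\sum_{\mathsf c}\varphi_L(\eta,\mathsf c)\,f_{\mathsf c}(\rho)\,d\eta ,
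\end{equation}
where $\varphi_L(\eta,\mathsf c)$ is the mean of $\varphi(\xi/L)$ over $B(\eta,\mathsf c)$. The image of $1_U(\eta)\varphi(\xi)\,d\xi\,d\eta$ in $Q$ has a bounded density of compact support.

If $\varphi_L(\eta,\mathsf c)\ne0$, then $\mathsf c$ has length $O(L)$, by the choice of $U$. So when $f$ is replaced by $1$, the right side of (\ref{9.2}) stays bounded. Applying (F1) to truncations of the corresponding function on $Q/\Gamma$ shows that this function is integrable. Hence $\sup_z|F|\in L^1(\Omega)$. By Theorem \ref{t8}, the left side of (\ref{9.2}) tends to $0$.

Finally, fix $\eta$, and suppose that $\mathsf c/L$ tends to a maximal uniquely ergodic lamination $\xi_\infty$ with $[\xi_\infty]\ne[\eta]$. Any projective limit of points $\xi\in B(\eta,\mathsf c)$ has intersection number $0$ with $\xi_\infty$, and so equals $[\xi_\infty]$. The second condition defining $B$ then shows that the limits of $\xi/L$ lie between $e^{-\delta}\xi_\infty$ and $e^\delta\xi_\infty$.

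Such $\xi_\infty$ have full Thurston measure. So replacing $\varphi_L(\eta,\mathsf c)$ by $\varphi(\mathsf c/L)$ in (\ref{9.2}) causes an error whose upper limit as $L\to\infty$ tends to $0$ with $\delta$. This proves (\ref{9.1}). For the last assertion, average an arbitrary $f\in C(X)$ over the finite stabilizer of $\mathsf c_0$. $\square$

\begin{corollary}
Let $g\ge3$, and let $\rho:\pi_1(\Sigma)\to SU(2)$ have dense image. Then the holonomy angles of the nonseparating simple closed geodesics, ordered by length, are equidistributed for the measure {\rm (\ref{1.1})}.
\end{corollary}
\Proof Apply Theorem \ref{t9} with $\beta=1$ and with $f$ a class function of $h_1$. Let $\chi_k$ be the character of dimension $k$. By Witten's formula [Wi,JW], the conjugacy class of $h_1$ has density proportional to $\sum_kk^{2-2g}\chi_k(h_1)^2$ with respect to Haar measure. Since $\chi_k=\sin k\theta/\sin\theta$, this is (\ref{1.1}). $\square$

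\medskip
\noindent{\em Example.} In genus $3$ the law (\ref{1.1}) is $30\,\pi^{-5}\,\theta^2(\pi-\theta)^2\,d\theta$. As $g\to\infty$ it converges to the Sato--Tate law $\frac2\pi\sin^2\theta\,d\theta$.

\vspace{0.2in}
\noindent{\Large\bf References}
\medskip

[ABEM] Athreya, J., Bufetov, A., Eskin, A., Mirzakhani, M., Lattice point asymptotics and volume growth on Teichm\"uller space, {\em Duke Math. J.} {\bf 161} (2012), 1055--1111.

[BL] Bass, H., Lubotzky, A., Automorphisms of groups and of schemes of finite type, {\em Israel J. Math.} {\bf 44} (1983), 1--22.

[BH] B\'enard, T., He, W., Multislicing and effective equidistribution for random walks on some homogeneous spaces, arXiv:2409.03300.

[BZ] B\'enard, T., Zhang, Z., Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime, arXiv:2605.27008.

[BCCT] Bennett, J., Carbery, A., Christ, M., Tao, T., The Brascamp--Lieb inequalities: finiteness, structure and extremals, {\em Geom. Funct. Anal.} {\bf 17} (2008), 1343--1415.

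[BFLM] Bourgain, J., Furman, A., Lindenstrauss, E., Mozes, S., Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus, {\em J. Amer. Math. Soc.} {\bf 24} (2011), 231--280.

[BEFR] Brown, A., Eskin, A., Filip, S., Rodriguez Hertz, F., Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method, preprint (2025).

[CDM] Cantat, S., Dupont, C., Martin-Baillon, F., Dynamics on Markov surfaces: classification of stationary measures, arXiv:2404.01721.

[DD] DeWitt, J., Dolgopyat, D., Conservative coexpanding on average diffeomorphisms, arXiv:2503.06855.

[ES] Erlandsson, V., Souto, J., {\em Mirzakhani's Curve Counting and Geodesic Currents}, Birkh\"auser, 2022.

[EM] Eskin, A., Margulis, G., Recurrence properties of random walks on finite volume homogeneous manifolds, in {\em Random Walks and Geometry}, de Gruyter, 2004.

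[F] Forni, G., Deviation of ergodic averages for area-preserving flows on surfaces of higher genus, {\em Ann. of Math.} {\bf 155} (2002), 1--103.

[FG] Forni, G., Goldman, W., Mixing flows on moduli spaces of flat bundles over surfaces, in {\em Geometry and Physics II}, Oxford University Press, 2018.

[G1] Goldman, W., The symplectic nature of fundamental groups of surfaces, {\em Advances in Math.} {\bf 54} (1984), 200--225.

[G2] Goldman, W., Ergodic theory on moduli spaces, {\em Ann. of Math.} {\bf 146} (1997), 475--507.

[Hi] Hitchin, N., Flat connections and geometric quantization, {\em Comm. Math. Phys.} {\bf 131} (1990), 347--380.

[HM] Hubbard, J., Masur, H., Quadratic differentials and foliations, {\em Acta Math.} {\bf 142} (1979), 221--274.

[J] Jeffrey, L.C., Group cohomology construction of the cohomology of moduli spaces of flat connections on 2-manifolds, {\em Duke Math. J.} {\bf 77} (1995), 407--429.

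[JK] Jeffrey, L.C., Kirwan, F.C., Intersection theory on moduli spaces of holomorphic bundles of arbitrary rank on a Riemann surface, {\em Ann. of Math.} {\bf 148} (1998), 109--196.

[JW] Jeffrey, L.C., Weitsman, J., Toric structures on the moduli space of flat connections on a Riemann surface: volumes and the moment map, {\em Advances in Math.} {\bf 106} (1994), 151--168.

[LN] Lange, H., Narasimhan, M.S., Maximal subbundles of rank two vector bundles on curves, {\em Math. Ann.} {\bf 266} (1983), 55--72.

[Ma1] Masur, H., Uniquely ergodic quadratic differentials, {\em Comment. Math. Helv.} {\bf 55} (1980), 255--266.

[Ma2] Masur, H., Interval exchange transformations and measured foliations, {\em Ann. of Math.} {\bf 115} (1982), 169--200.

[Ma3] Masur, H., Logarithmic law for geodesics in moduli space, {\em Contemp. Math.} {\bf 150} (1993), 229--245.

[Mi] Mirzakhani, M., Growth of the number of simple closed geodesics on hyperbolic surfaces, {\em Ann. of Math.} {\bf 168} (2008), 97--125.

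[PP] Parry, W., Pollicott, M., The Chebotarov theorem for Galois coverings of Axiom A flows, {\em Ergodic Theory Dynam. Systems} {\bf 6} (1986), 133--148.

[PX] Previte, J., Xia, E., Topological dynamics on moduli spaces II, {\em Trans. Amer. Math. Soc.} {\bf 354} (2002), 2475--2494.

[V] Veech, W., The Teichm\"uller geodesic flow, {\em Ann. of Math.} {\bf 124} (1986), 441--530.

[W] Weinstein, A., The symplectic structure on moduli space, in {\em The Floer Memorial Volume}, Birkh\"auser, 1995.

[Wi] Witten, E., On quantum gauge theories in two dimensions, {\em Comm. Math. Phys.} {\bf 141} (1991), 153--209.

\end{document}
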